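\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\el}[1]{\mathbf{e}\bigl(#1\bigr)}

\begin{document}
\title[Cyclic relation modules]{Groups with cyclic relation modules which are not one-relator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We exhibit a two-generator virtually free group which has a cyclic relation module but no one-relator presentation. In particular, a finite presentation can have a relation gap. The same construction gives a hypoabelian one-relator group which is not residually solvable, disproving a conjecture of Linton.
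\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a finitely generated free group, $R$ a normal subgroup, and $Q=F/R$. Conjugation makes $R^{\ab}=R/[R,R]$ a $\Z Q$-module, the \emph{relation module} of the presentation. Write $d_F(R)$ for the least number of normal generators of $R$, and $d_Q(R^{\ab})$ for the least number of module generators of $R^{\ab}$. Then $d_F(R)\geq d_Q(R^{\ab})$, and the presentation has a \emph{relation gap} if the inequality is strict. Bestvina and Brady \cite{BB97} showed that $d_F(R)$ can be infinite while $d_Q(R^{\ab})$ is finite. The corresponding problem for finite presentations dates from the 1970s; see \cite{Gru76} and the survey \cite{Har15}.

\begin{question}[Relation gap problem]\label{Q: gap}
Can a presentation with $d_F(R)<\infty$ have a relation gap?
\end{question}

Dunwoody \cite{Dun72} showed that a given generating set of $R^{\ab}$ need not lift to a set of normal generators of $R$. Bridson and Tweedale \cite{BT07} found virtually free groups whose relation modules have unexpectedly few generators; see also \cite{GL08}. What is missing for those candidates is a lower bound on $d_F(R)$, since the usual homological bounds apply equally to $d_Q(R^{\ab})$. The smallest case of the problem was raised by Harlander; see \cite{Har15} and \cite{Lin24b}.

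\begin{question}\label{Q: cyclic}
If $R^{\ab}$ is a cyclic $\Z Q$-module, must $Q$ be a one-relator group?
\end{question}

Linton \cite{Lin24b} proved that the answer to Question \ref{Q: cyclic} is yes when $Q$ is right orderable.

\begin{remark}
Question \ref{Q: gap} is closely related to Wall's $D(2)$ problem, cf. \cite{BT07} and \cite{Man09}, for which a counterexample was recently announced in \cite{OAI26}. The statement announced there concerns homotopy types of finite complexes and does not address Question \ref{Q: cyclic}. We make no use of it, and we have not determined whether a relation gap can also be extracted from that example.
\end{remark}

The class of a word $z\in R$ generates $R^{\ab}$ exactly when the surjection $F/\ncl{z}\to Q$ has perfect kernel. Thus Question \ref{Q: cyclic} asks about the perfect normal subgroups of one-relator groups. All of these lie in the intersection $G^{(\omega)}$ of the derived series. For the rational derived series, the picture is complete.

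\begin{theorem}[{\cite[Thm. 1.1]{Lin24a}}]\label{Th: Linton}
Let $G=F/\ncl{w}$. There are $r\in F$ and $k\geq 1$ such that $w\in r^k[\ncl{r},\ncl{r}]$ and $G_{\mathbb{Q}}^{(\omega+1)}=G_{\mathbb{Q}}^{(\omega)}=\ncl{r}_G$.
\end{theorem}

Linton conjectured \cite[\S 4.1]{Lin24a} that the same holds for the ordinary derived series, with $k=1$. This would give affirmative answers to both parts of the next question.

\begin{question}\label{Q: Linton}
Let $G$ be a one-relator group. Is $G^{(\omega)}$ perfect? Is $G/G^{(\omega)}$ a one-relator group?
\end{question}

Our main result answers Question \ref{Q: gap} in the affirmative and Question \ref{Q: cyclic} in the negative.

\begin{theorem}\label{Th: gap}
Let $F$ be the free group on $y,t$. Put
$$b=ty^2t^{-1},\qquad a=yb^{-1},\qquad z=bab^{-1}a^2b^{-2}a^{-5},$$
and let $R$ be the normal closure of $z$ and $y^4$. Then $Q=F/R$ is virtually free, the $\Z Q$-module $R^{\ab}$ is generated by the class of $z$, and $Q$ is not isomorphic to any one-relator group. In particular,
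$$d_Q(R^{\ab})=1<2=d_F(R).$$
\end{theorem}

There are infinitely many such groups on any number $d\geq2$ of generators (Corollary \ref{Cor: infinitely many}). Both parts of Question \ref{Q: Linton} have negative answers as well.

\begin{theorem}\label{Th: derived}
Let $\Gamma=\langle a,t\mid ba^3b^{-1}=a^5\rangle$, where $b=tat^{-1}$. Then $\Gamma^{(\omega)}$ is a nonabelian free group. Hence $\Gamma$ is hypoabelian but not residually solvable, and its derived series has length exactly $\omega\cdot2$. Moreover, $\Gamma/\Gamma^{(\omega)}$ is not a one-relator group.
\end{theorem}

Our focus on hypoabelian groups is suggested by Gu's construction \cite{Gu20} of $\mathcal Z$-compactifiable manifolds which are not pseudo-collarable. There the issue is also whether certain surjections can have perfect kernels, and the groups are assembled by Whitehead doubling. Gu studies the commutator subgroup of a double as an amalgam of translates of a fixed piece. For a twisted double of a knot with hypoabelian group the outcome is hypoabelian, whereas for an untwisted double the commutator subgroup is perfect. A similar alternative arises for an algebraic double, whose piece is a one-relator group. For Theorem \ref{Th: gap} the relator is adjusted until a single homology class in a finite cover of the piece vanishes, which produces a perfect kernel. Theorem \ref{Th: derived} lies on the hypoabelian side. The algebraic double itself goes back to Baumslag \cite{Bau69}, and HNN extensions of finite groups were proposed as a source of relation gaps in \cite{BT07}. No result of \cite{Gu20} is needed in the proofs.

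The paper is arranged as follows. Notation is fixed in \S\ref{Section: conventions}. In \S\ref{Section: doubles} we relate relation modules to perfect kernels and define doubles. Theorem \ref{Th: gap} is proved in \S\ref{Section: gap}, the essential calculation being Proposition \ref{Prop: untwisted}. Theorem \ref{Th: derived} is proved in \S\ref{Section: derived}.

\section{Conventions and notations}\label{Section: conventions}
We write $[g,h]=ghg^{-1}h^{-1}$. The normal closure of a subset $S$ of a group $G$ is $\ncl{S}_G$, or $\ncl{S}$ when $G$ is understood. If $N$ is normal in $G$, then $N^{\ab}$ is a left $\Z[G/N]$-module, with $g$ acting by $x\mapsto gxg^{-1}$. An element and its image in a quotient are usually denoted by the same letter. A \emph{one-relator group} is a quotient of a free group, of any rank, by the normal closure of one element.

The \emph{transfinite derived series} is given by $G^{(0)}=G$ and $G^{(\alpha+1)}=[G^{(\alpha)},G^{(\alpha)}]$, with intersections taken at limit ordinals. Its \emph{length} is the least $\alpha$ with $G^{(\alpha+1)}=G^{(\alpha)}$. An element lies in $G^{(\omega)}$ if and only if it is killed by every homomorphism from $G$ to a solvable group. We call $G$ \emph{residually solvable} if $G^{(\omega)}=1$, and \emph{hypoabelian} if $G^{(\alpha)}=1$ for some $\alpha$. The latter holds if and only if $G$ has no nontrivial perfect subgroup. The derived series of a nonabelian free group has length $\omega$ and ends at the trivial group.

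Two standard results will be used. For the first, see \cite[Ch. IV.2]{LS77} and \cite[Ch. I.5, Ch. II.2.6]{Ser80}.

\begin{lemma}\label{Lemma: HNN}
Let $c,c'$ be elements of the same order in a group $C$, and let $G=\langle C,t\mid tct^{-1}=c'\rangle$.
\begin{enumerate}[(i)]
\item\label{HNN embed} The group $C$ embeds in $G$.
\item\label{HNN Britton} \emph{(Britton's lemma)} Suppose $g_0t^{\pm1}g_1\cdots t^{\pm1}g_m=1$ with $m\geq1$ and $g_i\in C$. Then the word contains a subword $tg_it^{-1}$ with $g_i\in\langle c\rangle$, or $t^{-1}g_it$ with $g_i\in\langle c'\rangle$.
\item\label{HNN free product} A normal subgroup $L$ of $G$ with $L\cap\langle c\rangle=1$ is a free product of a free group and conjugates of $L\cap C$.
\end{enumerate}
Furthermore, the fundamental group of a finite graph of finite groups is virtually free.
\end{lemma}

\begin{lemma}[\cite{KMS60}, \cite{FKS72}]\label{Lemma: finite subgroups}
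Every finite subgroup of a one-relator group is cyclic.
\end{lemma}

Indeed, by those references, the elements of finite order in a one-relator group generate a free product of finite cyclic groups. A finite subgroup of a free product is conjugate into a factor.

\section{Perfect kernels, hypoabelian groups, and doubles}\label{Section: doubles}

\subsection{Relation modules and perfect kernels}

\begin{lemma}\label{Lemma: perfect kernel}
Let $R$ be a normal subgroup of a free group $F$, and let $z\in R$. Put $G=F/\ncl{z}$ and $P=\ker(G\to F/R)$. The class of $z$ generates the module $R^{\ab}$ if and only if $P$ is perfect.
\end{lemma}
\begin{proof}
We have $P=R/\ncl{z}$, so $P^{\ab}=R/\bigl([R,R]\ncl{z}\bigr)$. This is the quotient of $R^{\ab}$ by the submodule generated by the class of $z$.
\end{proof}

In particular, if $G$ is hypoabelian and $z$ generates $R^{\ab}$, then $R=\ncl{z}$. For Theorem \ref{Th: gap} we therefore need a one-relator group which is not hypoabelian, together with a perfect normal subgroup whose quotient can be identified.

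\subsection{Doubles}

\begin{definition}
Let $H=\langle y,b\mid z(y,b)\rangle$ and let $k\geq1$. The \emph{$k$-double} of this presentation is the one-relator group
$$D=\langle y,t\mid z(y,ty^kt^{-1})\rangle=\langle y,b,t\mid z(y,b),\ ty^kt^{-1}=b\rangle.$$
\end{definition}

Let $K$ be the kernel of the homomorphism $D\to\Z$ with $y\mapsto0$ and $t\mapsto1$. Writing $y_i=t^iyt^{-i}$, the Reidemeister--Schreier method gives
\begin{equation}\label{chain}
K=\langle\, y_i\ (i\in\Z)\mid z(y_i,y_{i+1}^k)\ (i\in\Z)\,\rangle.
\end{equation}
Thus $K$ is built from a chain of copies of $H$. The next result finds a perfect subgroup of $K$ by examining one link of the chain.

\begin{proposition}\label{Prop: perfect}
Let $D$ be the $k$-double of $H=\langle y,b\mid z\rangle$. Let $n\geq1$, and put $N=\ncl{b^n}_H$ and $\Phi=H/N$. Suppose that
\begin{equation}\label{untwisted condition}
y^{kn}\in[N,N].
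\end{equation}
Then $P=\ncl{y^{kn}}_D$ is perfect, and
$$D/P\cong\langle \Phi,t\mid ty^kt^{-1}=b\rangle.$$
\end{proposition}
\begin{proof}
In $D$ we have $b^n=ty^{kn}t^{-1}$, so $P=\ncl{b^n}_D$. Hence the natural homomorphism $H\to D$ carries $N$ into $P$, and (\ref{untwisted condition}) gives $y^{kn}\in[P,P]$. As $[P,P]$ is normal in $D$, it contains $P$. Adding the relator $b^n$ to the second presentation of $D$ gives the stated description of $D/P$.
\end{proof}

\begin{example}
Take $H=\langle y,b\mid byb^{-1}=y^2\rangle$ and $k=n=1$. Then $D$ is Baumslag's group \cite{Bau69}, $\Phi$ is trivial, and Proposition \ref{Prop: perfect} recovers the fact that $[D,D]$ is perfect. Here $D/P\cong\Z$, so no gap results.
\end{example}

\section{Cyclic relation modules without one-relator presentations}\label{Section: gap}
We shall arrange Condition (\ref{untwisted condition}) with $\Phi$ finite and noncyclic.

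\subsection{An extension of the semidihedral group}
Let
\begin{equation}\label{H}
H=\langle a,b\mid bab^{-1}a^2=a^5b^2\rangle,\qquad y=ab,
\end{equation}
and put $N=\ncl{b^2}_H$ and $\Phi=H/N$. The pair $y,b$ is a basis of the free group on $a,b$. So $H=\langle y,b\mid z\rangle$, where $z=bab^{-1}a^2b^{-2}a^{-5}$ and $a=yb^{-1}$.

\begin{lemma}\label{Lemma: semidihedral}
The group $\Phi$ is the semidihedral group $\Z/8\rtimes\Z/2$ of order $16$, in which $a$ has order $8$, $b$ has order $2$, and $bab^{-1}=a^3$. In particular, $\Phi$ is not cyclic. The element $y^2=a^4$ has order $2$ in $\Phi$.
\end{lemma}
\begin{proof}
Setting $b^2=1$ in (\ref{H}) gives $\Phi=\langle a,b\mid b^2=1,\ bab^{-1}=a^3\rangle$. Then $a=b^2ab^{-2}=a^9$, so $a^8=1$. Every element has the form $a^ib^j$, whence $|\Phi|\leq16$. On the other hand, $\Phi$ maps onto the stated semidirect product. Finally, $y^2=a(bab^{-1})b^2=a^4$.
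\end{proof}

It follows that $y^4\in N$. The relator of $H$ has been chosen so that more is true.

\begin{proposition}\label{Prop: untwisted}
In $H$ we have $y^4\in[N,N]$.
\end{proposition}
\begin{proof}
We calculate in $E=H/[N,N]$. Write the $\Z\Phi$-module $V=N^{\ab}$ additively, and denote the inclusion $V\to E$ by $\xi\mapsto\el{\xi}$. Thus
$$\el{\xi}\,\el{\eta}=\el{\xi+\eta},\qquad g\,\el{\xi}=\el{g\xi}\,g\qquad(\xi,\eta\in V,\ g\in E).$$
Inside $\el{\,\cdot\,}$ the group acts through $\Phi$, so there we may use $a^8=1$ and $ba^j=a^{3j}b$.

Both $b^2$ and $a^8$ lie in $N$. Define $v,x\in V$ by $\el{v}=b^2$ and $\el{x}=a^8$. Since an element commutes with its own powers,
$$bv=v,\qquad ax=x.$$
The defining relation of $H$ becomes
\begin{equation}\label{relation in E}
bab^{-1}=a^5b^2a^{-2}=\el{a^5v}\,a^3.
\end{equation}
Conjugate (\ref{relation in E}) by $b$. Using $ba^5v=a^{15}bv=a^7v$, we obtain
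\begin{align*}
b^2ab^{-2}&=\el{ba^5v}\,\bigl(\el{a^5v}\,a^3\bigr)^3\\
&=\el{(a^7+a^5+a^8+a^{11})v}\,a^9\\
&=\el{(1+a^3+a^5+a^7)v+x}\,a.
\end{align*}
The left side also equals $\el{v}\,a\,\el{-v}=\el{(1-a)v}\,a$. Comparing the two expressions gives
$$x=-(a+a^3+a^5+a^7)v.$$
Now apply $a$ to this equation. Since $ax=x$,
\begin{equation}\label{x}
x=-(1+a^2+a^4+a^6)v.
\end{equation}

Next, by (\ref{relation in E}),
$$y^2=a\,(bab^{-1})\,b^2=a\,\el{a^5v}\,a^3\,\el{v}=\el{(a^6+a^4)v}\,a^4.$$
Squaring and using (\ref{x}),
$$y^4=\el{(1+a^4)(a^6+a^4)v}\,a^8=\el{(1+a^2+a^4+a^6)v+x}=1.$$
So $y^4$ is trivial in $E$, as required.
\end{proof}

\begin{remark}
Proposition \ref{Prop: untwisted} can be checked independently by Fox calculus. The map $r\mapsto(\partial r/\partial a,\partial r/\partial b)$ embeds the relation module of $\Phi$ on the generators $a,b$ into $(\Z\Phi)^2$. Under this map,
\begin{align*}
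z&\longmapsto\bigl(b-1-a-a^2,\ \ 1-a^3-a^5-a^5b\bigr),\\
(ab)^4&\longmapsto\bigl((1+a^4)(1+ab),\ \ (1+a^4)(a+a^4b)\bigr).
\end{align*}
The second vector is the first multiplied on the left by $a^5-a^4-a^7-ab$.
\end{remark}

\begin{remark}
The simpler relator $bab^{-1}a^{-3}$ gives the same quotient $\Phi$, but it fails Condition (\ref{untwisted condition}): the homomorphism to $\Z$ with $a\mapsto0$ and $b\mapsto1$ does not kill $y^4$. The word $z$ is this relator multiplied by $a^5b^{-2}a^{-5}$. The extra factor plays the part of a change in the twisting number of a Whitehead double.
\end{remark}

\subsection{The relation gap}

\begin{proof}[Proof of Theorem \ref{Th: gap}]
The group $G=F/\ncl{z}$ is the $2$-double of $H=\langle y,b\mid z\rangle$, and the kernel of $G\to Q$ is $P=\ncl{y^4}_G$. By Proposition \ref{Prop: untwisted}, Condition (\ref{untwisted condition}) holds with $k=n=2$. Proposition \ref{Prop: perfect} shows that $P$ is perfect. By Lemma \ref{Lemma: perfect kernel}, the class of $z$ generates $R^{\ab}$. Since $R$ is a nontrivial free group, $R^{\ab}\neq0$, so $d_Q(R^{\ab})=1$.

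Proposition \ref{Prop: perfect} also gives
$$Q\cong\langle\Phi,t\mid ty^2t^{-1}=b\rangle.$$
By Lemma \ref{Lemma: semidihedral}, both $y^2$ and $b$ have order $2$ in $\Phi$. So $Q$ is an HNN extension of the finite group $\Phi$. By Lemma \ref{Lemma: HNN}, it is virtually free and contains $\Phi$. As $\Phi$ is not cyclic, Lemma \ref{Lemma: finite subgroups} shows that $Q$ is not a one-relator group. Hence $d_F(R)\geq2$, and equality holds by the definition of $R$.
\end{proof}

\begin{corollary}\label{Cor: infinitely many}
For every $d\geq2$ there are infinitely many pairwise non-isomorphic virtually free groups $Q'=F'/R'$, with $F'$ free of rank $d$, such that $d_{Q'}(R'^{\,\ab})=1$ and $d_{F'}(R')=2$. None of them is a one-relator group.
\end{corollary}
\begin{proof}
Let $F'$ have basis $u,t,s_1,\dots,s_{d-2}$, and let $m\geq1$. Define $\psi:F\to F'$ by $\psi(y)=u^m$ and $\psi(t)=t$, and let $R'=\ncl{\psi(z),u^{4m}}$. By Theorem \ref{Th: gap} we have $y^4\in\ncl{z}[R,R]$. Applying $\psi$ gives $u^{4m}\in\ncl{\psi(z)}[R',R']$, so the class of $\psi(z)$ generates $R'^{\,\ab}$.

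Since $y$ has order $4$ in $\Phi$, the group $Q'=F'/R'$ is
$$\Bigl(Q\underset{y=u^m}{*}\langle u\mid u^{4m}\rangle\Bigr)*\langle s_1\rangle*\cdots*\langle s_{d-2}\rangle.$$
This is the fundamental group of a finite graph of finite groups, and it contains $\Phi$. So it is virtually free and is not a one-relator group. The exponent sums of $y$ and $t$ in $z$ are $-2$ and $0$. Therefore $Q'^{\,\ab}\cong\Z^{d-1}\oplus\Z/2m$, which determines $m$.
\end{proof}

\begin{remark}
Our lower bound excludes only one-relator presentations. Since $Q^{\ab}$ has rank one, the deficiency of $Q$, maximized over all finite presentations, is $0$ or $1$. We have not decided which. If it is $1$, then the best deficiency attainable for $Q$ depends on the generating set. If it is $0$, then the plus construction with respect to $P$ on the presentation complex of $G$ is a counterexample to the $D(2)$ problem with virtually free fundamental group; compare \cite{Man09}. Our examples also leave Question \ref{Q: gap} untouched for finite groups and for torsion-free groups.
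\end{remark}

\section{A hypoabelian one-relator group which is not residually solvable}\label{Section: derived}
Let $B=\langle a,b\mid ba^3b^{-1}=a^5\rangle$. The group $\Gamma$ of Theorem \ref{Th: derived} is the $1$-double of $B$, with $a$ in the role of $y$. Both $a$ and $b$ have infinite order in $B$, so
$$\Gamma=\langle B,t\mid tat^{-1}=b\rangle$$
is an HNN extension. It belongs to a family studied by Brunner \cite{Bru80}.

\subsection{The order of $a$ in solvable quotients}
The first lemma adapts the order argument of \cite{Bau69} from finite quotients to solvable ones.

\begin{lemma}\label{Lemma: finite order}
If $f:\Gamma\to S$ is a homomorphism to a solvable group, then $f(a)$ has finite order, and this order is prime to $15$.
\end{lemma}
\begin{proof}
We suppress $f$, and show by induction on $j$ that $a$ has finite order modulo $S^{(j)}$. This is trivial for $j=0$. Suppose $a^e\in S^{(j)}$ with $e\geq1$. Since $b$ is conjugate to $a$, also $b^e\in S^{(j)}$. Iterating the relation of $B$ and raising to the $e$-th power gives
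$$b^e\,(a^e)^{3^e}\,b^{-e}=(a^e)^{5^e}.$$
The elements $a^e$ and $b^e$ commute modulo $S^{(j+1)}$. Hence $a^{e(5^e-3^e)}\in S^{(j+1)}$, which completes the induction.

Now let $e$ be the order of $a$ in $S$. The conjugate elements $a^3$ and $a^5$ have equal orders, so $\gcd(e,3)=\gcd(e,5)$. Both must therefore be $1$.
\end{proof}

These orders are nevertheless unbounded. Large $p$-quotients of similar chains of Baumslag--Solitar groups appear in \cite{Gle16}; here induced modules suffice.

\begin{lemma}\label{Lemma: infinite order}
We have $\Gamma^{(\omega)}\cap\langle a\rangle=1$.
\end{lemma}
\begin{proof}
We construct finite $2$-groups $S_0\leq S_1\leq\cdots$ and elements $g_s\in S_s$ of order $2^s$ such that
\begin{equation}\label{2-groups}
g_{s-1}\,g_s^3\,g_{s-1}^{-1}=g_s^5\qquad(s\geq1).
\end{equation}
Start with $S_0=1$ and $g_0=1$. Given $S_{s-1}$ and $g_{s-1}$, let $\lambda$ be the unit $5\cdot3^{-1}$ of $\Z/2^s$. The unit group has order $2^{s-1}$, so letting $g_{s-1}$ act by $\lambda$ makes $\Z/2^s$ a module over $\langle g_{s-1}\rangle$. Put
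$$W_s=\Z[S_{s-1}]\otimes_{\Z\langle g_{s-1}\rangle}\Z/2^s,\qquad S_s=W_s\rtimes S_{s-1},\qquad g_s=1\otimes1\in W_s.$$
Then $g_s$ has order $2^s$ and satisfies (\ref{2-groups}).

By (\ref{chain}), the kernel $K$ of $\Gamma\to\Z$ has generators $a_i=t^iat^{-i}$ and relations $a_{i+1}a_i^3a_{i+1}^{-1}=a_i^5$, for $i\in\Z$. Fix $s$. Send $a_i$ to $g_{s-i}$ for $0\leq i<s$, and send every other $a_i$ to $1$. The relations with $0\leq i<s$ are preserved by (\ref{2-groups}). The others are preserved because $a_i\mapsto1$. So there is a homomorphism $K\to S_s$ under which $a=a_0$ has order $2^s$.

Since $[\Gamma,\Gamma]\leq K$, we have $\Gamma^{(\omega)}\leq K^{(\omega)}$, and this subgroup dies in the solvable group $S_s$. Thus $a^e\in\Gamma^{(\omega)}$ implies that $2^s$ divides $e$ for all $s$, and so $e=0$.
\end{proof}

\subsection{The intersection of the derived series}
Let $\overline B=\Z[\frac1{15}]\rtimes\langle b\rangle$, where $b$ has infinite order and acts by multiplication by $\frac53$. Sending $a$ to $1\in\Z[\frac1{15}]$ and $b$ to $b$ defines a surjection $\varepsilon:B\to\overline B$. Put $B_0=\ker\varepsilon$.

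\begin{lemma}\label{Lemma: intersection with B}
The group $B_0$ is free and nontrivial, and $B\cap\Gamma^{(\omega)}=B_0$.
\end{lemma}
\begin{proof}
Regard $B$ as an HNN extension of $\langle a\rangle$ with stable letter $b$. Since $B_0\cap\langle a\rangle=1$, Lemma \ref{Lemma: HNN}(\ref{HNN free product}) shows that $B_0$ is free. It contains $[a,bab^{-1}]$, which is nontrivial by Britton's lemma.

Let $f:\Gamma\to S$ be a homomorphism to a solvable group, and let $e$ be the order of $f(a)$. By Lemma \ref{Lemma: finite order}, $e$ is finite and prime to $15$. So $f(b)$ normalizes $\langle f(a)\rangle\cong\Z/e$ and acts on it by $5\cdot3^{-1}$. The reduction $\Z[\frac1{15}]\to\Z/e$ therefore extends to a homomorphism $\overline B\to S$ whose composite with $\varepsilon$ is $f|_B$. Hence $B_0\leq\Gamma^{(\omega)}$.

Conversely, let $L=\varepsilon(B\cap\Gamma^{(\omega)})$, a normal subgroup of $\overline B$. By the previous paragraph and Lemma \ref{Lemma: infinite order}, $L$ meets $\varepsilon(\langle a\rangle)=\Z$ trivially. Every nonzero element of $\Z[\frac1{15}]$ has a nonzero multiple in $\Z$, so $L$ meets $\Z[\frac1{15}]$ trivially. Two normal subgroups with trivial intersection commute. But $\Z[\frac1{15}]$ is its own centralizer in $\overline B$, and so $L=1$.
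\end{proof}

\begin{proof}[Proof of Theorem \ref{Th: derived}]
By Lemma \ref{Lemma: infinite order} and Lemma \ref{Lemma: HNN}(\ref{HNN free product}), the group $\Gamma^{(\omega)}$ is a free product of a free group and conjugates of $B\cap\Gamma^{(\omega)}$. By Lemma \ref{Lemma: intersection with B}, it is free and contains a nontrivial element $c\in B_0$.

Suppose $\Gamma^{(\omega)}$ were cyclic. Then $t$ would act on it by $\pm1$, so $t^2ct^{-2}c^{-1}=1$. Britton's lemma would give $c\in\langle a\rangle$, contrary to $B_0\cap\langle a\rangle=1$. Thus $\Gamma^{(\omega)}$ is a nonabelian free group. It follows that the subgroups $\Gamma^{(\omega+j)}$, $j\geq0$, decrease strictly and that $\Gamma^{(\omega\cdot2)}=1$.

For the last assertion, Lemma \ref{Lemma: intersection with B} embeds the two-generator group $\overline B$ in $\Gamma/\Gamma^{(\omega)}$. Finitely generated subgroups of one-relator groups are finitely presented \cite{JL25}, so it is enough to see that $\overline B$ is not finitely presented. By \cite[Thm. A]{BS78}, a finitely presented solvable group with a surjection onto $\Z$ is an ascending HNN extension of a finitely generated subgroup of the kernel. For $\overline B$, that subgroup would be a nonzero cyclic subgroup of $\Z[\frac1{15}]$ carried into itself by multiplication by $\frac53$ or by $\frac35$. No such subgroup exists.
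\end{proof}

\end{document}
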